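\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,esint,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathbb A}
\newcommand{\cH}{\mathcal H}
\newcommand{\HS}{\mathscr H}
\newcommand{\PP}{\mathscr P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Reg}{Reg}
\DeclareMathOperator{\Sing}{Sing}

\begin{document}
\title[Obstacle problems with Dini and square-Dini coefficients]{Sharp free boundary regularity for obstacle problems with Dini and square-Dini coefficients}
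\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the classical obstacle problem for quadratic energies with rough coefficients. If their mean oscillation is square-Dini, the whole free boundary is rectifiable and has locally finite $(n-1)$-dimensional measure. If it is Dini, blow-ups are unique and the free boundary has a $C^1$ stratification. For $C^{0,\alpha}$ coefficients, the regular set and the top singular stratum lie locally in $C^{1,\alpha}$ hypersurfaces. Examples show that the first condition is necessary for finite measure, that the second is necessary for the stratification, and that the exponent is optimal.
\end{abstract}
\maketitle

\section{Introduction}

This note determines how regular the coefficients of an obstacle problem must be for its free boundary to have the classical structure. Let $\Omega\subset\R^n$ be open, $n\ge2$, and assume that for some $\lambda\geq1$
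\begin{itemize}
\item[(H1)] $\A:\Omega\to\R^{n\times n}$ is measurable and symmetric, and $\lambda^{-1}I\le\A\le\lambda I$;
\item[(H2)] $f:\Omega\to\R$ is measurable, and $\lambda^{-1}\le f\le\lambda$.
\end{itemize}
A \emph{solution} is a nonnegative $u\in H^1_{\rm loc}(\Omega)$ which, in each ball $B\Subset\Omega$, minimizes
\[
\int_B\big(\la\A\nabla v,\nabla v\ra+2fv\big)\,dx
\]
among nonnegative functions with the same trace. Its free boundary is $\Gamma_u:=\partial\{u=0\}\cap\Omega$. A \emph{blow-up} at $x\in\Gamma_u$ is a limit of $u_{x,r}(y):=r^{-2}u(x+ry)$ along a sequence $r\downarrow0$. We write $x\in\Reg(u)$ if some blow-up has the form $\frac12\la\xi,y\ra_+^2$, and $x\in\Sing(u)$ otherwise.

Focardi, Gelli and Spadaro \cite{FGS} extended the theory of Caffarelli, Weiss and Monneau \cite{Ca98,We,Mo03} to Lipschitz $\A$ and H\"older $f$. They showed that $\Reg(u)$ is a $C^{1,\beta}$ hypersurface for some $\beta>0$, and that $\Sing(u)$ splits into strata covered by countably many $C^1$ submanifolds. Sobolev coefficients were treated in \cite{Ge,FGeS}. The most general version known to us is due to Andreucci and Focardi \cite{AF}. They prove the same statement for H\"older $\A$ and $f$, and their Weiss and Monneau formulas hold for Dini and double-Dini continuous data, respectively. These theorems give no bound on the measure of $\Gamma_u$, because regular points may accumulate at singular ones.

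We measure the coefficients by their mean oscillation. Denoting averages by a subscript, set
\[
\sigma(r):=\sup\Big\{\fint_B\big(|\A-\A_B|+|f-f_B|\big):\ B\subset\Omega\text{ a ball of radius at most }r\Big\}.
\]

\begin{theorem}\label{t:main}
Assume (H1), (H2) and $\sigma(0^+)=0$, and let $u$ be a solution. Then $\Reg(u)$ is relatively open in $\Gamma_u$, and all blow-ups at singular points are nonnegative quadratic forms. Moreover:
\begin{itemize}
\item[(i)] If $\int_0^1\sigma(t)^2\frac{dt}t<\infty$, then for every compact $K\subset\Omega$
\[
\big|\{\dist(\cdot,\Gamma_u\cap K)<\rho\}\big|\le C_K\,\rho\qquad\text{for all }\rho\in(0,1).
\]
In particular $\cH^{n-1}(\Gamma_u\cap K)<\infty$. The set $\Gamma_u$ is $(n-1)$-rectifiable. The set $\Sigma_k$ of singular points at which every blow-up has a kernel of dimension at most $k$ is countably $k$-rectifiable.
\item[(ii)] If $\int_0^1\sigma(t)\frac{dt}t<\infty$, then the blow-up is unique at every point of $\Gamma_u$, and $\Reg(u)$ is a $C^1$ hypersurface. For $k=0,\dots,n-1$, the set $S_k$ of singular points whose blow-up has a $k$-dimensional kernel is locally contained in a $k$-dimensional $C^1$ submanifold.
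\item[(iii)] If $\A,f\in C^{0,\alpha}$ with $\alpha\in(0,1)$, then $\Reg(u)$ is a $C^{1,\alpha}$ hypersurface, and $S_{n-1}$ is locally contained in a $C^{1,\alpha}$ hypersurface.
\end{itemize}
\end{theorem}

None of the three hypotheses can be relaxed, even for the Laplacian.

\begin{theorem}\label{t:sharp}
Let $\varpi:[0,\infty)\to[0,\infty)$ be continuous, concave and increasing, with $\varpi(0)=0$. There are a function $f:\R^n\to[\frac12,2]$ with $|f(x)-f(y)|\le\varpi(|x-y|)$, and two solutions $u_1,u_2$ for $\A\equiv I$ with a common free boundary $\Gamma=\Reg(u_1)=\Sing(u_2)\neq\emptyset$, such that for every open set $U$ meeting $\Gamma$:
\begin{itemize}
\item[(i)] if $\int_0^1\varpi(t)^2\frac{dt}t=\infty$, then $\cH^{n-1}(\Gamma\cap U)=\infty$;
\item[(ii)] if $\int_0^1\varpi(t)\frac{dt}t=\infty$, then both solutions have non-unique blow-ups at some point of $\Gamma\cap U$, and countably many $C^1$ hypersurfaces cannot cover $\Gamma\cap U$;
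\item[(iii)] if $\varpi(t)=t^\alpha$ with $\alpha\in(0,1)$, then $\Gamma=S_{n-1}$ for $u_2$, and $\Gamma\cap U$ lies in no $C^{1,\beta}$ hypersurface with $\beta>\alpha$.
\end{itemize}
\end{theorem}

To our knowledge, the measure bound in Theorem~\ref{t:main}(i) is new even for $\A\equiv I$ and H\"older $f$. The classical proof (cf.~\cite{Ca81,PSU}) differentiates the equation, and so needs one derivative of the data. The hypothesis in (i) allows discontinuous coefficients.

For $\A\equiv I$ and Dini $f$, the conclusions of (ii) go back to Blank \cite{Bl}, Monneau \cite{Mo09}, and Lindgren and Monneau \cite{LM}. Those works also estimate the modulus of continuity of the normal to $\Reg(u)$, and \cite{Bl} contains a non-Dini counterexample at a regular point. What is new in (ii) is the variable matrix $\A$. The dichotomy between regular and singular points for VMO data is due to Blank and Hao \cite{BH2}. The $C^{1,\beta}$ regularity of the top stratum was proved by Figalli and Serra \cite{FiSe} for constant coefficients, and by Savin and Yu \cite{SY} for fully nonlinear operators. We do not decide whether the square-Dini condition is necessary for rectifiability alone.

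The key point is a Weiss-type inequality whose error is \emph{quadratic} in the oscillation of the coefficients. We combine it with the Reifenberg theorem of Naber and Valtorta \cite{NV}, a method applied to other free boundary problems in \cite{EE,FoSp,AFS}. At singular points we replace Monneau's formula by an inequality for the projection on harmonic quadratic polynomials. That projection comes from Andersson, Shahgholian and Weiss \cite{ASW}. Chen, Feng, Li and Wang \cite{CFLW} found a comparison argument for it in a constant coefficient problem, and Theorem~\ref{t:Monneau} is a perturbed, discrete form of that argument. Part (iii) also relies on the frequency gap of Franceschini and Savin \cite{FrSa}.

Section~\ref{s:prel} collects the basic estimates, and Section~\ref{s:wm} contains the two inequalities. Parts (ii) and (iii) of Theorem~\ref{t:main} are proved in Section~\ref{s:reg}, part (i) in Section~\ref{s:meas}, and Theorem~\ref{t:sharp} in Section~\ref{s:ex}.

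\section{Preliminaries}\label{s:prel}

Unless stated otherwise, constants depend only on $n$ and $\lambda$. A solution satisfies the variational inequality $\int\la\A\nabla u,\nabla(v-u)\ra+f(v-u)\ge0$ for all competitors $v$. It is continuous, and by \cite[Proposition 2.1]{AF}
\begin{equation}\label{e:pde}
\dv(\A\nabla u)=f-\zeta,\qquad 0\le\zeta\le f\chi_{\{u=0\}}.
\end{equation}
We call $(x,r)$ \emph{admissible} if $x\in\Gamma_u$ and $\overline B_{4r}(x)\subset\Omega$. The estimates of Harnack, De Giorgi and Meyers, applied to \eqref{e:pde}, give $\gamma_0>0$ and $p_0>2$ such that for admissible pairs
\begin{equation}\label{e:growth}
\|u_{x,r}\|_{C^{0,\gamma_0}(B_2)}+\|\nabla u_{x,r}\|_{L^{p_0}(B_2)}\le C.
\end{equation}
We also have the nondegeneracy estimate of \cite{BH1}:
\begin{equation}\label{e:nondeg}
\sup_{B_r(x)}u\ge r^2/C\qquad\text{if }x\in\overline{\{u>0\}}\text{ and }B_r(x)\Subset\Omega.
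\end{equation}
Indeed, rescale to $B_1$. The competitors $(1\pm t\varphi^2)u$ give $\int\varphi^2u\le C\int u^2|\nabla\varphi|^2$. Since $u$ is a subsolution, it follows that $\sup_{B_s}u\le C(s'-s)^{-n-2}(\sup_{B_{s'}}u)^2$ for $s<s'\le1$. By iteration, $u=0$ in $B_{1/2}$ if $\sup_{B_1}u$ is small.

Let $c(x,r)$ be the average of the pair $(\A,f)$ on $B_r(x)$. Define $q$ by $\frac1q+\frac1{p_0}=\frac12$, and put
\[
\omega(x,r):=\Big(\fint_{B_r(x)}|(\A,f)-c(x,r)|^q\Big)^{1/q}.
\]
For admissible pairs, the John--Nirenberg and H\"older inequalities give
\begin{equation}\label{e:JN}
\omega(x,r)\le C_0\,\sigma(r),\qquad \omega(x,s)+|c(x,s)-c(x,r)|\le C_\theta\,\omega(x,r)\quad\text{for }\theta r\le s\le r.
\end{equation}

For a constant pair $c=(A_c,f_c)$ satisfying (H1) and (H2), a \emph{$c$-solution} is a solution with these coefficients. Such a function $v$ satisfies interior $C^{1,1}$ estimates and $\dv(A_c\nabla v)=f_c\chi_{\{v>0\}}$, see \cite{Ca98,PSU}. Two families of examples are
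\begin{align*}
\HS_c&:=\big\{\tfrac12(\la\xi,y\ra+a)_+^2:\ \la A_c\xi,\xi\ra=f_c,\ a\in\R\big\},\\
\PP_c&:=\big\{\tfrac12\la By,y\ra:\ B=B^T\ge0,\ \tr(A_cB)=f_c\big\}.
\end{align*}

\begin{theorem}[\cite{Ca98,We}]\label{t:class}
Every nonzero $2$-homogeneous $c$-solution belongs to $\HS_c\cup\PP_c$. If $v$ is a $c$-solution in $\R^n$ and $0\in\Gamma_v$, then either $v\in\PP_c$, or the blow-ups of $v$ at $0$ belong to $\HS_c$.
\end{theorem}

The second assertion follows from Weiss' formula. At a singular point the Weiss energy starts from the largest value attained by homogeneous solutions, so for an entire solution it is constant.

\begin{lemma}\label{l:comp}
Let $(x,r)$ be admissible, $w=u_{x,r}$ and $c=c(x,r)$. Let $v$ be the $c$-solution in $B_1$ with $v=w$ on $\partial B_1$. Then $\|v\|_{C^{1,1}(B_{1/2})}\le C$ and
\[
\|w-v\|_{H^1(B_1)}^2+\int_{\{v=0\}}w\le C\omega(x,r)^2 .
\]
\end{lemma}

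\begin{proof}
The first bound holds because $0\le v\le\sup_{B_1}w$. Write $\A,f$ for the rescaled coefficients, and let $z=w-v$. The equation for $v$ gives $\int\la A_c\nabla v,\nabla z\ra+f_cz=f_c\int_{\{v=0\}}w$. Together with the variational inequality for $w$, this yields
\[
\int\la A_c\nabla z,\nabla z\ra+f_c\int_{\{v=0\}}w\le\int\la(A_c-\A)\nabla w,\nabla z\ra+(f_c-f)z .
\]
By \eqref{e:growth}, the right hand side is at most $C\omega(x,r)\|z\|_{H^1}$.
\end{proof}

We shall need a local variant. Let $w$ be a solution, $v$ any $c$-solution, $z=w-v$, and $0\le\varphi\le1$ a cut-off function. The competitors $w-\varphi^2z$ and $v+\varphi^2z$ give the Caccioppoli inequality
\begin{equation}\label{e:cacc}
\int\la\A\nabla z,\nabla(\varphi^2z)\ra\le\int\la(A_c-\A)\nabla v,\nabla(\varphi^2z)\ra+(f_c-f)\varphi^2z .
\end{equation}

\begin{remark}[Compactness]\label{r:cpt}
Take admissible pairs $(x_j,r_j)$, possibly for different solutions and coefficients, with $\omega(x_j,r_j)\to0$. By \eqref{e:growth} and Lemma~\ref{l:comp}, along a subsequence $c(x_j,r_j)\to c$, and the rescalings converge uniformly and weakly in $H^1(B_1)$ to a $c$-solution $v$. By \eqref{e:nondeg}, limits in $B_1$ of rescaled free boundary points lie in $\Gamma_v$, and the rescalings eventually vanish on each compact subset of the interior of $\{v=0\}$. If $\sigma(0^+)=0$, $r_j\to0$ and the $x_j$ stay in a compact subset of $\Omega$, this applies in every ball, and $v$ is an entire $c$-solution.
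\end{remark}

\section{Weiss' and Monneau's type inequalities}\label{s:wm}

In this section we assume only (H1) and (H2).

\subsection{Weiss' inequality with quadratic error}
Set
\[
Zw(y):=\la y,\nabla w(y)\ra-2w(y),\qquad D(x,r):=\int_{B_1}(Zu_{x,r})^2 .
\]
Fix $\psi\in C^\infty([0,\infty))$ with $\psi'<0$ on $[0,\frac1{16\lambda})$ and $\psi=0$ elsewhere. With $Q_c(y):=\la A_c^{-1}y,y\ra$ and $k_c:=f_c^{-2}(\det A_c)^{-1/2}$, define
\[
\Phi(w;c):=k_c\int\Big(\psi(Q_c)\big(\la A_c\nabla w,\nabla w\ra+2f_cw\big)+4\psi'(Q_c)\,w^2\Big)dy .
\]
The integrand vanishes outside $B_{1/4}$. A change of variables shows that
\begin{equation}\label{e:affine}
\Phi(w;c)=\Phi(w^c;(I,1)),\qquad\text{where }w^c(z):=f_c^{-1}w(A_c^{1/2}z).
\end{equation}
We abbreviate $\Phi(x,r):=\Phi(u_{x,r};c(x,r))$.

\begin{theorem}\label{t:Weiss}
Let $\theta=\frac1{16\lambda}$, and let $(x,r)$ be admissible. Then
\begin{equation}\label{e:weiss}
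\Phi(x,r)-\Phi(x,\theta r)\ge C^{-1}D(x,\theta r)-C\omega(x,r)\big(\omega(x,r)+D(x,r)^{1/2}\big).
\end{equation}
Moreover, for $0\le\rho<r$,
\begin{equation}\label{e:diss}
\int_\rho^rD(x,t)\frac{dt}t\le C+C\int_\rho^r\omega(x,t)^2\frac{dt}t .
\end{equation}
\end{theorem}

\begin{proof}
Let $w,v,c$ be as in Lemma~\ref{l:comp}, and write $\omega=\omega(x,r)$ and $v_s=v_{0,s}$. Since $A_c\nabla Q_c=2y$, integration by parts gives the first variation
\begin{equation}\label{e:var}
\partial_w\Phi(v_s;c)[\varphi]=2k_cf_c\int_{\{v_s=0\}}\psi(Q_c)\,\varphi-4k_c\int\psi'(Q_c)\,\varphi\,Zv_s .
\end{equation}
Take $\varphi=Zv_s=s\,\partial_sv_s$, which vanishes on $\{v_s=0\}$. We obtain
\begin{equation}\label{e:frozen}
\Phi(v;c)-\Phi(v_\theta;c)=4k_c\int_\theta^1\int|\psi'(Q_c)|(Zv_s)^2\,dy\,\frac{ds}s\ge C^{-1}\int_{B_1}(Zv_\theta)^2 .
\end{equation}
For the last step, keep only $s\in[\frac12,1]$ and $|y|\le\theta/s$, where $Q_c\le\frac1{64\lambda}$.

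Next we bound the derivative of $\Phi$ in $c$. By \eqref{e:affine}, $\Phi(v_s;c')=\Phi(\tilde v;c)$ with $\tilde v(y)=\frac{f_c}{f_{c'}}v_s(A_{c'}^{1/2}A_c^{-1/2}y)$. Since $v_s\in W^{2,\infty}(B_{1/2})$, the map $c'\mapsto\tilde v$ is differentiable in $H^1(B_{1/4})$ at $c'=c$. Its derivatives have the form $\varphi=bv_s+\la My,\nabla v_s\ra$, and these vanish on $\{v_s=0\}$. So \eqref{e:var} gives $|\partial_c\Phi(v_s;c)|\le C\|Zv_s\|_{L^2(B_{1/2})}$ for $s\in\{\theta,1\}$.

The functional $\Phi$ is a polynomial of degree two in $w$ and is smooth in $c$. Hence its second derivatives are bounded on bounded subsets of $H^1$. For $s\in\{\theta,1\}$, Taylor's formula, \eqref{e:JN}, \eqref{e:var} and Lemma~\ref{l:comp} give
\[
|\Phi(x,sr)-\Phi(v_s;c)|\le C\omega^2+C\omega\|Zv\|_{L^2(B_{1/2})}\le C\omega\big(\omega+D(x,r)^{1/2}\big).
\]
Lemma~\ref{l:comp} also gives $\int_{B_1}(Zv_\theta)^2\ge\frac12D(x,\theta r)-C\omega^2$. Thus \eqref{e:weiss} follows from \eqref{e:frozen}.

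Now sum \eqref{e:weiss} over the radii $\theta^js$. By \eqref{e:growth}, $\Phi$ and $D$ are bounded. Young's inequality therefore yields, for every $N$,
\[
\sum_{j=0}^ND(x,\theta^js)\le C+C\sum_{j=0}^N\omega(x,\theta^js)^2 .
\]
Keep the indices with $\theta^js>\rho$ and integrate over $s\in(\theta r,r)$ against $ds/s$. This proves \eqref{e:diss}.
\end{proof}

\subsection{Monneau's inequality for the quadratic part}
For a symmetric matrix $B$ write $B^\circ:=B-\frac{\tr B}nI$, and let $Y(z):=(z\otimes z)^\circ$. Fix a smooth radial function $\eta\ge0$, compactly supported in $\{0<|z|<\lambda^{-1/2}\}$, and put
\[
T(w):=\int w\,\eta\,Y\,dz,\qquad T(x,r):=T\big((u_{x,r})^{c(x,r)}\big).
\]
We normalize $\eta$ so that $T(\frac12\la Bz,z\ra)=B^\circ$. The map $T$ annihilates affine functions. For bounded $w$, the matrix $T(w^c)$ is Lipschitz in $c$.

Let $\kappa$ be the compactly supported radial function with $\kappa'(t)=-t^{-n-3}\int_t^{2t}\eta(s)s^{n+3}ds$. It is smooth, nonnegative, and equal to a positive constant near $0$. Since $\Delta(\kappa Y)=(\kappa''+\frac{n+3}t\kappa')Y=(\eta-2^{n+4}\eta(2\,\cdot))Y$, we have
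\begin{equation}\label{e:T}
T(w)-T(w_{0,1/2})=\int w\,\Delta(\kappa Y)\,dz .
\end{equation}

\begin{theorem}\label{t:Monneau}
For every $\eps\in(0,\frac1{2n}]$ there is $\delta>0$ with the following property. Let $(x,r)$ be admissible, and put $r_j=2^{-j}r$, $\omega_j=\omega(x,r_j)$ and $T_j=T(x,r_j)$. Assume that $\sum_j\omega_j<\infty$, and that for all $j\geq0$
\[
\omega_j\le\delta,\qquad\dist_{L^\infty(B_1)}\big(u_{x,r_j},\PP_{c(x,r_j)}\big)\le\delta .
\]
Then $T_j$ converges to a matrix $T_\infty$, and
\begin{align}
|T_0-T_\infty|&\le C\big(|T_0|^2-|T_\infty|^2\big)+C'\textstyle\sum_j\omega_j,\label{e:M1}\\
|T_0-T_\infty|^2&\le C\eps+C\textstyle\sum_j\omega_j .\label{e:M2}
\end{align}
\end{theorem}

\begin{proof}
Let $c_j=c(x,r_j)$ and $w_j=(u_{x,r_j})^{c_j}$. Put
\[
m_j(z)=f_{c_j}^{-1}\,\zeta(x+r_jA_{c_j}^{1/2}z),\qquad \mm_j=\int\kappa\,m_j|z|^2\,dz .
\]
Then $0\le m_j\le C$, and $m_j=0$ on $\{w_j>0\}$. By \eqref{e:pde} and \eqref{e:growth}, we have $\Delta w_j=1-m_j+\dv F_j+g_j$ with $\|F_j\|_{L^1}+\|g_j\|_{L^1}\le C\omega_j$. Since $\int\kappa Y=0$, \eqref{e:T} and \eqref{e:JN} give
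\begin{equation}\label{e:drift}
T_j-T_{j+1}=-\int\kappa\,m_jY\,dz+O(\omega_j).
\end{equation}

Choose $B_j\ge0$ of trace one with $|w_j-\frac12\la B_jz,z\ra|\le C\delta$ for $|z|<\lambda^{-1/2}$. Then both $T_j$ and $T_{j+1}$ equal $B_j^\circ+O(\delta)$. Let $B\ge0$ have trace one, and multiply \eqref{e:drift} by the traceless matrix $T_j+T_{j+1}-2B^\circ$. We get
\[
|T_j-B^\circ|^2-|T_{j+1}-B^\circ|^2\ge2\int\kappa\,m_j\la(B-B_j)z,z\ra\,dz-C\delta\,\mm_j-C\omega_j .
\]
Where $\kappa m_j\ne0$ we have $\la B_jz,z\ra\le\min\{C\delta,|z|^2\}$. Split the integral at $|z|=2^{-N}/C$ with $C$ large, and rescale the inner part. This gives
\[
\int\kappa\,m_j\la B_jz,z\ra\,dz\le C4^N\delta\,\mm_j+C2^{-N(n+2)}\mm_{j+N}.
\]
Choosing first $N$ large and then $\delta\le\eps$ small, we arrive at
\begin{equation}\label{e:step}
|T_j-B^\circ|^2-|T_{j+1}-B^\circ|^2\ge2\int\kappa\,m_j\la Bz,z\ra\,dz-\eps(\mm_j+\mm_{j+N})-C\omega_j .
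\end{equation}

Take $B=I/n$ and sum over $j<l$:
\[
\frac1n\sum_{j<l}\mm_j\le|T_0|^2-|T_l|^2+\eps\sum_{j=l}^{l+N-1}\mm_j+C\sum_j\omega_j .
\]
The $\mm_j$ are bounded, so $\sum\mm_j<\infty$. By \eqref{e:drift}, $T_j$ converges. Letting $l\to\infty$ and using \eqref{e:drift} again gives \eqref{e:M1}, and also $\sum\mm_j\le C+C\sum\omega_j$. Finally, sum \eqref{e:step} with $B=B_0$ and drop the integral, which is nonnegative. This gives \eqref{e:M2}.
\end{proof}

\section{Regularity of the free boundary}\label{s:reg}

\subsection{Classification of blow-ups}
We begin with an improvement of flatness.

\begin{lemma}\label{l:flat}
For each $\gamma\in(0,1)$ there are $\tau\in(0,\frac14)$ and $\delta>0$ with the following property. Let $(x,r)$ be admissible and let $h\in\HS_{c(x,r)}$. Suppose that
\[
\|u_{x,r}-h\|_{L^2(B_1)}\le\eps\le\delta,\qquad\omega(x,r)\le\delta\eps .
\]
Then there is $h'\in\HS_{c(x,\tau r)}$ with $\|u_{x,\tau r}-h'\|_{L^2(B_1)}\le\tau^\gamma\eps$. The vectors $\xi,\xi'$ of $h,h'$ satisfy $|\xi-\xi'|\le C\eps$.
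\end{lemma}

\begin{proof}
The constants $\tau$ and $C$ are fixed at the end. Suppose the claim fails along a sequence $\delta_j\to0$, for rescalings $u_j$ with averages $c_j$ and for $h_j=\frac12(\la\xi_j,y\ra+a_j)_+^2$. By Remark~\ref{r:cpt} we may assume that $c_j\to c$, $\xi_j\to\xi$, and that $u_j$ and $h_j$ have the same limit. The origin lies on the free boundary of that limit, so $a_j\to0$.

By \eqref{e:cacc}, the functions $w_j=(u_j-h_j)/\eps_j$ are bounded in $H^1_{\rm loc}(B_1)$. Let $w$ be a weak limit, so that $\|w\|_{L^2(B_1)}\le1$. On compact subsets of $\{\la\xi,y\ra<0\}$, both $u_j$ and $h_j$ eventually vanish. On compact subsets of $\{\la\xi,y\ra>0\}$, both are eventually positive. The oscillation of the coefficients is $o(\eps_j)$. Hence $w=0$ in the first half-ball, and $\dv(A_c\nabla w)=0$ in the second, with zero trace on the flat boundary. Boundary regularity gives, in $B_{1/2}$,
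\[
\big|w(y)-\la\xi,y\ra_+(a+\la b,y\ra)\big|\le C_1|y|^3,\qquad\la A_c\xi,b\ra=0,\qquad|a|+|b|\le C_1 .
\]

Let $c_j'$ be the average at the smaller scale, so that $c_j'-c_j=o(\eps_j)$. Since $\la A_c\xi,b\ra=0$, there are $t_j=1+o(\eps_j)$ such that
\[
g_j:=\tfrac12\big(t_j\la\xi_j+\eps_jb,y\ra+a_j+\eps_ja\big)_+^2\in\HS_{c_j'} .
\]
Moreover $(g_j-h_j)/\eps_j\to\la\xi,y\ra_+(a+\la b,y\ra)$ uniformly. So $h'=(g_j)_{0,\tau}$ approximates $(u_j)_{0,\tau}$ in $L^2(B_1)$ with error at most $(C_1|B_1|^{1/2}\tau+o(1))\eps_j$. This is a contradiction if $C_1|B_1|^{1/2}\tau<\tau^\gamma$ and $C>C_1$.
\end{proof}

\begin{proposition}\label{p:dich}
Assume $\sigma(0^+)=0$. Then $\Reg(u)$ is relatively open in $\Gamma_u$. For every compact $K\subset\Sing(u)$,
\[
\lim_{r\downarrow0}\,\sup_{x\in K}\dist_{L^\infty(B_1)}\big(u_{x,r},\PP_{c(x,r)}\big)=0 .
\]
\end{proposition}

\begin{proof}
Fix $\gamma,\tau,\delta$ as in Lemma~\ref{l:flat}. Suppose that an admissible pair satisfies
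\begin{equation}\label{e:start}
\dist_{L^2(B_1)}\big(u_{x,r},\HS_{c(x,r)}\big)<\delta,\qquad C_0\sigma(r)\le\delta^2 .
\end{equation}
Put $r_j=\tau^jr$, $\eps_0=\delta$ and $\eps_{j+1}=\max\{\tau^\gamma\eps_j,\,C_0\sigma(r_{j+1})/\delta\}$. Then $\eps_j\le\delta$, $\eps_j\to0$ and $\omega(x,r_j)\le\delta\eps_j$. Iterating the lemma gives $h_j^x\in\HS_{c(x,r_j)}$, with vectors $\xi_j(x)$, such that
\begin{equation}\label{e:iter}
\|u_{x,r_j}-h^x_j\|_{L^2(B_1)}\le\eps_j,\qquad|\xi_{j+1}(x)-\xi_j(x)|\le C\eps_j .
\end{equation}
In particular $x$ is regular. Conversely, a regular point $x_0$ satisfies \eqref{e:start} for some small $r$. By continuity, so do all nearby points of $\Gamma_u$, with the same $r$. Hence $\Reg(u)$ is open.

If the second claim fails, there are $x_j\in K$ and $s_j\to0$ such that $u_{x_j,s_j}$ converges to an entire $c$-solution $v\notin\PP_c$ with $0\in\Gamma_v$. By Theorem~\ref{t:class}, some $v_{0,t}$ is within $\delta/2$ of $\HS_c$. Then $(x_j,ts_j)$ satisfies \eqref{e:start} for large $j$. So $x_j$ is regular, a contradiction.
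\end{proof}

\subsection{Regular free boundary points}

\begin{theorem}\label{t:reg}
If $\int_0^1\sigma(t)\frac{dt}t<\infty$, then blow-ups at regular points are unique, and $\Reg(u)$ is a $C^1$ hypersurface. If $\A,f\in C^{0,\alpha}$ with $\alpha\in(0,1)$, it is of class $C^{1,\alpha}$.
\end{theorem}

\begin{proof}
Let $x_0\in\Reg(u)$. Then \eqref{e:iter} holds for all $x\in\Gamma_u$ near $x_0$, with $r_j$ and $\eps_j$ independent of $x$. The Dini condition gives $\sum\eps_j<\infty$, so $\xi_j(x)\to\xi(x)$ uniformly. As in Lemma~\ref{l:flat}, the offsets of the $h^x_j$ tend to $0$ uniformly. By \eqref{e:growth}, $u_{x,s}\to\frac12\la\xi(x),y\ra_+^2$ in $L^\infty(B_1)$ as $s\downarrow0$, uniformly in $x$.

Let $x,x'$ be two such points, with $r_{j+1}<4|x-x'|\le r_j$ and $j$ large. Then $h_j^x$ and a translate of $h_j^{x'}$ differ by at most $2\eps_j$ in $L^2(B_{3/4})$. On a ball of fixed size in $B_{3/4}$, both are bounded below by a positive constant. Their square roots are affine there, so $|\xi_j(x)-\xi_j(x')|\le C\eps_j$. Therefore
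\begin{equation}\label{e:normal}
|\xi(x)-\xi(x')|\le C\textstyle\sum_{i\ge j}\eps_i .
\end{equation}

By the uniform convergence and \eqref{e:nondeg}, for each $\eps>0$ there is $s>0$, independent of $x$, such that for $|y|<s$
\[
u(x+y)>0\ \text{ if }\la\xi(x),y\ra>\eps|y|,\qquad u(x+y)=0\ \text{ if }\la\xi(x),y\ra<-\eps|y| .
\]
Hence each line parallel to $\xi(x_0)$ and close to $x_0$ meets $\Gamma_u$ exactly once near $x_0$. The resulting graph is differentiable, with normal $\xi/|\xi|$. By \eqref{e:normal} it is $C^1$. In the H\"older case take $\gamma>\alpha$. Then $\eps_j=O(r_j^\alpha)$, and $\xi\in C^{0,\alpha}$.
\end{proof}

\subsection{Singular free boundary points}

\begin{theorem}\label{t:sing}
Assume $\int_0^1\sigma(t)\frac{dt}t<\infty$. Then each $x\in\Sing(u)$ has a unique blow-up $p_x$. The convergence $u_{x,r}\to p_x$ in $L^\infty(B_1)$ is uniform on compact subsets of $\Sing(u)$. Near any point of $S_k$, the set $\Sing(u)$ is contained in a $k$-dimensional $C^1$ submanifold.
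\end{theorem}

\begin{proof}
Let $K\subset\Sing(u)$ be compact. By \eqref{e:JN}, as $r\downarrow0$ we have $\sum_j\omega(x,2^{-j}r)\to0$, and $c(x,r)$ converges, both uniformly on $K$. By Proposition~\ref{p:dich}, for any $\eps$, Theorem~\ref{t:Monneau} applies at all $x\in K$ once $r$ is small.

An element $p\in\PP_c$ is determined by $T(p^c)$, continuously. So $u_{x,2^{-j}r}$ converges to a quadratic form $p_x$. Since $p_x$ is homogeneous, it is the only blow-up. The uniformity follows from \eqref{e:M2} and Proposition~\ref{p:dich}.

Put $P_x=p_x(\cdot-x)$. Let $x,x'\in K$ and $s=|x-x'|$. Both $P_x$ and $P_{x'}$ are within $o(s^2)$ of $u$ on $B_s(x)$. Since they are polynomials of degree two,
\begin{equation}\label{e:whit}
|D^l(P_x-P_{x'})(x)|=o(s^{2-l}),\qquad l=0,1,2 .
\end{equation}
Whitney's extension theorem gives $G\in C^2(\R^n)$ with $\nabla G(x)=0$ and $D^2G(x)=D^2p_x$ for $x\in K$. At a point of $S_k$, the matrix $D^2G$ has rank $n-k$. The implicit function theorem concludes the proof.
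\end{proof}

By \eqref{e:whit}, the map $x\mapsto p_x$ is continuous, so $S_{n-1}$ is closed in $\Omega$. On compact subsets of $S_{n-1}$, the next result improves \eqref{e:whit} to $O(s^{2+\alpha-l})$. We can then take $G\in C^{2,\alpha}$, which completes the proof of Theorem~\ref{t:main}(ii) and (iii).

\begin{proposition}\label{p:top}
Let $\A,f\in C^{0,\alpha}$ with $\alpha\in(0,1)$, and let $K\subset S_{n-1}$ be compact. Then $\|u_{x,r}-p_x\|_{L^2(B_1)}\le C_Kr^\alpha$ for all $x\in K$ and all $r$ below some $r_0>0$.
\end{proposition}

\begin{proof}
Here constants may depend on $u$, the coefficients and $K$. At each $x\in K$ we apply the change of variables in \eqref{e:affine} and a rotation, so that $\A(x)=I$, $f(x)=1$ and $p_x=\frac12y_n^2$. Put
\[
p^b:=\tfrac12(y_n-b)^2,\qquad E(x,r):=\min_b\|u_{x,r}-p^b\|_{L^2(B_1)},
\]
and let $b(x,r)$ be a minimizer. Both $E$ and $b$ tend to $0$ uniformly as $r\downarrow0$. Comparing two consecutive scales gives
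\begin{equation}\label{e:b}
|b(x,r)-2b(x,2r)|\le C\big(E(x,r)+E(x,2r)\big).
\end{equation}
It is enough to prove $E(x,r)\le Cr^\alpha$. Indeed, multiplying \eqref{e:b} by $r$ and summing over smaller dyadic scales then gives $|b(x,r)|\le Cr^\alpha$.

\emph{Step 1: linearization.} Suppose the bound fails. Then there are $x_j\in K$ and $r_j\to0$ such that $\eps_j:=E(x_j,r_j)$ satisfies
\[
r_j^\alpha=o(\eps_j),\qquad E(x_j,Rr_j)\le2R^\alpha\eps_j\quad\text{for }1\le R\le r_0/r_j .
\]
Let $b_j=b(x_j,r_j)$ and $w_j=(u_{x_j,r_j}-p^{b_j})/\eps_j$. By \eqref{e:b}, we have $\fint_{B_R}w_j^2\le CR^{4+2\alpha}$ for each $R\geq1$ and large $j$. The rescaled coefficients equal $(I,1)+o(\eps_j)$ locally uniformly. By \eqref{e:cacc}, a subsequence converges weakly in $H^1_{\rm loc}(\R^n)$ to some $w$. This limit has the same growth and satisfies $\|w\|_{L^2(B_1)}=1$. The minimality of $b_j$ gives $\int_{B_1}wy_n=0$.

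By \eqref{e:pde},
\begin{equation}\label{e:wj}
\dv(\A_j\nabla w_j)=-\zeta_j/\eps_j+\dv F_j+g_j,\qquad F_j,g_j\to0\text{ locally uniformly}.
\end{equation}
So $\nu:=-\Delta w$ is a nonnegative measure, supported on $H=\{y_n=0\}$. Since $w_j\ge0$ on $\{y_n=b_j\}$, the trace of $w$ on $H$ is nonnegative. Lower semicontinuity in \eqref{e:cacc} gives $\int\varphi^2w\,d\nu\le0$. Thus $w$ solves the thin obstacle problem.

\emph{Step 2: behaviour at infinity.} Put $t(R):=\la T(w_{0,R})e_n,e_n\ra$. It depends only on the part of $w$ that is even in $y_n$, and this part also solves the thin obstacle problem. If it is nonzero, its Almgren frequency is nondecreasing, and the limit at infinity is at most $2+\alpha$. That limit is the degree of a nonzero homogeneous solution (cf.~\cite{PSU}). By \cite[Theorem 1]{FrSa}, no such degree lies in $(2,3)$. So the frequency is at most $2$.

It follows that the even parts of $w_{0,R}$, $R\geq1$, are bounded in $H^1_{\rm loc}$. Their limits as $R\to\infty$ are $2$-homogeneous solutions, possibly zero. By \cite{GP}, these are harmonic polynomials $P$ with $P\ge0$ on $H$, and hence $\partial_{nn}P\le0$. We conclude that $\limsup_{R\to\infty}t(R)\le0$. Moreover, by \eqref{e:T},
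\begin{equation}\label{e:t}
t(R)-t(R/2)=\frac1n\int\kappa|z|^2\,d(-\Delta w_{0,R})\ge0 .
\end{equation}

\emph{Step 3: conclusion.} Apply \eqref{e:M1} at $(x_j,Rr_j)$, where $T_\infty=(e_n\otimes e_n)^\circ$. Since $T$ annihilates affine functions,
\[
T(x_j,Rr_j)=T_\infty+\eps_jT(w_{0,R})+o(\eps_j).
\]
Dividing by $\eps_j$, we find $|T(w_{0,R})|\le Ct(R)$ for every $R>0$. Together with Step 2, this forces $t\equiv0$ and $T(w)=0$.

By \eqref{e:t}, the measure $\nu$ is supported at the origin. Since $\nu\in H^{-1}_{\rm loc}$, it vanishes. So $w$ is a harmonic polynomial of degree at most two. It is affine, because $T(w)=0$. The conditions $w\ge0$ on $H$, $\int_{B_1}wy_n=0$ and $w\not\equiv0$ then show that $w$ is a constant $a>0$.

By \eqref{e:wj}, the local maximum principle \cite[Theorem 8.17]{GT} applies to $a-w_j$. It gives $\liminf_j w_j(0)\ge a$. But $w_j(0)=-b_j^2/(2\eps_j)\le0$, a contradiction.
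\end{proof}

\section{Measure and rectifiability of the free boundary}\label{s:meas}

In this section we again assume only (H1) and (H2). The main estimate involves the coefficients only through balls centred on the free boundary.

\begin{theorem}\label{t:cover}
Let $0<\rho\le r$, and let $F\subset\Gamma_u$ satisfy $\diam F\le r$. Suppose that for all $y\in F$ the pair $(y,r)$ is admissible and $\int_\rho^r\omega(y,t)^2\frac{dt}t\le M$. Then $F$ can be covered by $e^{C(1+M)}(r/\rho)^{n-1}$ balls of radius $\rho$.
\end{theorem}

By \eqref{e:JN}, this implies the Minkowski bound in Theorem~\ref{t:main}(i). It also shows that, for arbitrary bounded measurable coefficients, compact subsets of $\Gamma_u$ have upper Minkowski dimension at most $n-1+C\sigma(0^+)^2$.

\subsection{Mean flatness}
For a measure $\mu$ and $1\le k\le n-1$, set
\[
\beta_\mu(x,s)^2:=\inf_Ls^{-k-2}\int_{B_s(x)}\dist(y,L)^2\,d\mu(y),\qquad
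N_k(x,s):=\min_V\int_{B_1}|\nabla_Vu_{x,s}|^2 .
\]
Here $L$ ranges over affine $k$-planes, and $V$ over $(k+1)$-dimensional subspaces. By \eqref{e:growth}, \eqref{e:nondeg} and the Poincar\'e inequality,
\begin{equation}\label{e:N}
N_{n-1}(x,s)\ge1/C\qquad\text{for all admissible }(x,s).
\end{equation}

\begin{lemma}\label{l:beta}
If $(x,s)$ is admissible and $\mu$ is a finite measure on $\Gamma_u\cap B_s(x)$, then
\[
N_k(x,s)\,\inf_L\int\dist(y,L)^2\,d\mu(y)\le Cs^2\int D(y,2s)\,d\mu(y).
\]
\end{lemma}

\begin{proof}
We may assume that $\mu$ is a probability measure. Let $\ell_1\ge\dots\ge\ell_n$ be the eigenvalues of its covariance matrix, with orthonormal eigenvectors $v_i$. The infimum is at most $n\ell_{k+1}$. For fixed $z$, the function $y\mapsto\la z-y,\nabla u(z)\ra-2u(z)$ is affine. Its variance is at most its second moment, that is,
\[
\sum_i\ell_i\la v_i,\nabla u(z)\ra^2\le\int\big(\la z-y,\nabla u(z)\ra-2u(z)\big)^2d\mu(y).
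\]
Integrate over $z\in B_s(x)\subset B_{2s}(y)$. This gives $\ell_{k+1}s^{n+2}N_k(x,s)\le(2s)^{n+4}\int D(y,2s)\,d\mu(y)$.
\end{proof}

\begin{lemma}\label{l:strip}
For each $\eps>0$ there is $\delta_0>0$ with the following property. If $(y,t)$ is admissible and $D(y,t)+\omega(y,t)^2\le\delta_0$, then $\Gamma_u\cap B_{t/2}(y)$ lies within distance $\eps t$ of a hyperplane.
\end{lemma}

\begin{proof}
Argue by contradiction using Remark~\ref{r:cpt}. The limit is a nonzero $2$-homogeneous $c$-solution. By Theorem~\ref{t:class}, its free boundary is contained in a hyperplane.
\end{proof}

\subsection{Packing and covering}
We use the discrete Reifenberg theorem \cite[Theorem 3.4]{NV}, which provides dimensional constants $\delta_R,C_R>0$ with the following property. Let $B_{r_i}(x_i)\subset B_{2t}(x)$ be disjoint balls with centres in $B_t(x)$, and let $\nu=\sum r_i^k\delta_{x_i}$. Suppose that
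\begin{equation}\label{e:NV}
\int_{B_\ell(z)}\int_0^\ell\beta_\nu(y,s)^2\,\frac{ds}s\,d\nu(y)<\delta_R\,\ell^k\qquad\text{for all }B_\ell(z)\subset B_{2t}(x).
\end{equation}
Then $\nu(B_t(x))\le C_Rt^k$.

\begin{lemma}\label{l:pack}
There is a dimensional constant $\eta_0>0$ with the following property. Let $\{B_{r_i}(x_i)\}$ be a finite disjoint family, and let $\mu=\sum r_i^k\delta_{x_i}$ and $R>0$. Let $g_i\ge0$ satisfy $\int_{r_i}^Rg_i(s)\frac{ds}s\le\eta_0$. Suppose that
\begin{equation}\label{e:pack}
\beta_\mu(x_j,s)^2\le\Big(1+\frac{\mu(B_s(x_j))}{s^k}\Big)\,s^{-k}\sum_{x_i\in B_s(x_j)}r_i^kg_i(s)
\end{equation}
whenever $s\le R$ and $B_s(x_j)$ contains at least two centres. Then $\mu_t:=\sum_{r_i\le t}r_i^k\delta_{x_i}$ satisfies $\mu_t(B_t(x))\le C_Rt^k$ for all $x$ and all $t\le R/2$.
\end{lemma}

\begin{proof}
The claim is trivial for $t<\min r_i$. Assume that it holds for all radii up to $t/2$. Then
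\begin{equation}\label{e:crude}
\mu_s(B_s(z))\le C_2s^k\qquad\text{for all $z$ and all }s\le4t,
\end{equation}
with $C_2$ dimensional. Indeed, the atoms with $r_i\le s/8$ are controlled by covering $B_s(z)$ with balls of radius $s/8$. By disjointness, there are only boundedly many other atoms.

Let $\nu$ be the restriction of $\mu_t$ to $B_t(x)$. We have $\beta_\nu(x_j,s)\le\beta_\mu(x_j,s)$. The latter vanishes unless $B_s(x_j)$ contains two centres, and in that case every centre $x_i$ in this ball has $r_i<s$. Insert \eqref{e:pack} in the left hand side of \eqref{e:NV}, exchange the two sums, and use \eqref{e:crude}. The result is at most
\[
(1+C_2)\,C_2\sum_{x_i\in B_{2\ell}(z),\ r_i<\ell}r_i^k\int_{r_i}^\ell g_i(s)\frac{ds}s\le(1+C_2)\,C_2^2\,\eta_0\,(2\ell)^k .
\]
So \eqref{e:NV} holds if $\eta_0$ is small, and the claim follows for $t$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:cover}]
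Let $k=n-1$, fix $\rho$, and set
\[
J(y,s):=\int_\rho^s\big(D(y,t)+\omega(y,t)^2\big)\frac{dt}t .
\]
Consider all $r\ge\rho$ and all sets $F\subset\Gamma_u$ with $\diam F\le r$, such that $(y,r)$ is admissible and $J(y,r)\le E$ for each $y\in F$. Let $\mathcal V(E)$ be the least constant such that each of these sets can be covered by $\mathcal V(E)(r/\rho)^k$ balls of radius $\rho$. Clearly $\mathcal V(E)=0$ for $E<0$. By \eqref{e:diss}, it suffices to find $\delta=\delta(n,\lambda)>0$ such that
\begin{equation}\label{e:rec}
\mathcal V(E)\le C\big(1+\mathcal V(E-\delta)\big).
\end{equation}

\emph{Step 1: the covering.} We may assume that $r>100\rho$. After splitting $F$ into boundedly many pieces, we may also assume that $\diam F\le r/100$. The points with $J(y,r/100)\le E-\delta$ are covered using $\mathcal V(E-\delta)$, so we remove them from $F$. For $y\in F$, let $s_y$ be the least $s\in[\rho,r/100]$ with $J(y,s)\ge E-\delta$. Then
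\[
J(y,r)-J(y,s_y)\le\delta,\qquad\text{and}\qquad J(y,s_y)=E-\delta\ \text{ if }s_y>\rho .
\]
The function $d(x):=\inf_{y\in F}(s_y+|x-y|)$ is $1$-Lipschitz, and $\rho\le d(z)\le s_z$ for $z\in F$. Choose a maximal disjoint family of balls $B_{r_i}(x_i)$ with $x_i\in F$ and $r_i=d(x_i)/10$. This family is finite, and the balls $B_{3r_i}(x_i)$ cover $F$.

Every $z\in F\cap B_{3r_i}(x_i)$ has $s_z\ge d(z)\ge7r_i$. If $7r_i\le\rho$, one ball of radius $\rho$ covers this piece. Otherwise $J(z,7r_i)\le E-\delta$ on the piece, and $\mathcal V(E-\delta)(7r_i/\rho)^k$ balls cover it. Since $r_i\ge\rho/10$, inequality \eqref{e:rec} follows once we prove
\begin{equation}\label{e:goal}
\textstyle\sum_ir_i^k\le Cr^k .
\end{equation}

\emph{Step 2: the packing estimate.} Choose $y_i\in F$ with $s_{y_i}+|x_i-y_i|\le11r_i$. Then
\begin{equation}\label{e:pinch}
\int_{11r_i}^r\big(D(y_i,t)+\omega(y_i,t)^2\big)\frac{dt}t\le\delta .
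\end{equation}
We verify \eqref{e:pack} for $\mu=\sum r_i^k\delta_{x_i}$ and $R=r/48$. Let $\Lambda\ge11$ and $\eps>0$ be constants to be chosen. Let $s\le R$, and suppose that $B_s(x_j)$ contains at least two centres. In particular $r_j<s$.

Assume first that all centres $x_i\in B_s(x_j)$ have $r_i\le s/\Lambda$. Then the corresponding $y_i$ lie in $B_{2s}(x_j)$. Apply Lemma~\ref{l:beta} and \eqref{e:N} at $(x_j,2s)$ to the measure $\sum_{x_i\in B_s(x_j)} r_i^k\delta_{y_i}$. Since $|x_i-y_i|\le11r_i$, we get
\[
\beta_\mu(x_j,s)^2\le Cs^{-k}\sum_{x_i\in B_s(x_j)}r_i^k\big(D(y_i,4s)+(r_i/s)^2\big).
\]

Assume instead that some $x_i\in B_s(x_j)$ has $r_i>s/\Lambda$. By \eqref{e:pinch}, there is $t\in[24s,48s]$ with $D(y_j,t)+\omega(y_j,t)^2\le\delta/\log2$. Also $B_s(x_j)\subset B_{t/2}(y_j)$. If $\delta\le\delta_0(\eps)\log 2$, Lemma~\ref{l:strip} gives
\[
\beta_\mu(x_j,s)^2\le C\eps^2\,\frac{\mu(B_s(x_j))}{s^k}\le C\eps^2\Lambda^k\,\frac{r_i^k}{s^k}\,\frac{\mu(B_s(x_j))}{s^k}.
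\]

In both cases \eqref{e:pack} holds with
\[
g_i(s)=C\big(D(y_i,4s)+(r_i/s)^2\big)\chi_{\{s\ge\Lambda r_i\}}+C\eps^2\Lambda^k\chi_{\{s<\Lambda r_i\}} .
\]
By \eqref{e:pinch}, we have $\int_{r_i}^Rg_i\frac{ds}s\le C(\delta+\Lambda^{-2}+\eps^2\Lambda^k\log\Lambda)$. This is at most $\eta_0$ if we choose $\Lambda$, $\eps$ and $\delta$ suitably, in that order. Lemma~\ref{l:pack} with $t=r/96$ now yields \eqref{e:goal}.
\end{proof}

\subsection{Rectifiability}
Let $\Gamma_*$ be the set of $x\in\Gamma_u$ at which $\omega(x,t)^2/t$ is integrable near $t=0$.

\begin{theorem}\label{t:rect}
For $1\le k\le n-1$, the set $\Gamma^k:=\{x\in\Gamma_*:\ \liminf_{s\downarrow0}N_k(x,s)>0\}$ is countably $k$-rectifiable. In particular, $\Gamma_*=\Gamma^{n-1}$ is countably $(n-1)$-rectifiable.
\end{theorem}

\begin{proof}
By \eqref{e:diss}, we have $\int_0^sD(x,t)\frac{dt}t\to0$ as $s\downarrow0$ for each $x\in\Gamma_*$. Let $C$ be the constant of Lemma~\ref{l:beta}. Then $\Gamma^k$ is covered by countably many compact sets $F\subset\Gamma_u$ of the following kind. For some $R,\tau>0$ and all $y\in F$, the pair $(y,2R)$ is admissible, and
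\[
N_k(y,s)\ge\tau\ \text{ for }s\le R,\qquad\int_0^{2R}D(y,t)\frac{dt}t\le\frac{\eta_0\tau}C .
\]
By Lemma~\ref{l:beta}, any family of disjoint balls of equal radius centred on $F$ satisfies \eqref{e:pack}, with $g_i(s)=C\tau^{-1}D(x_i,2s)$. Letting the radius tend to $0$ in Lemma~\ref{l:pack}, we get $\cH^k(F\cap B_t(x))\le C't^k$ for $t\le R/2$.

Let $\mu$ be the restriction of $\cH^k$ to $F$. Lemma~\ref{l:beta} and Fubini's theorem give
\[
\int\int_0^{R/2}\beta_\mu(x,s)^2\frac{ds}s\,d\mu(x)\le\frac{CC'}{\tau}\int\int_0^{R}D(y,t)\frac{dt}t\,d\mu(y)<\infty .
\]
By Azzam and Tolsa \cite{AT}, a finite measure is $k$-rectifiable if, at almost every point, its upper $k$-density is positive and finite and $\int_0^1\beta_\mu^2\frac{ds}s<\infty$. Hence $F$ is $k$-rectifiable.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{t:main}(i)]
By \eqref{e:JN}, we have $\Gamma_*=\Gamma_u$. Let $x\in\Sing(u)$. If $N_k(x,s_j)\to0$ for some $s_j\downarrow0$, then some blow-up at $x$ is invariant along a $(k+1)$-dimensional subspace. Thus $\Sigma_k\subset\Gamma^k$ for $k\ge1$. If points $x_j\in\Gamma_u\setminus\{x\}$ converge to $x$, then a blow-up along the radii $|x_j-x|$ vanishes at a unit vector. So the points of $\Sigma_0$ are isolated, and $\Sigma_0$ is countable.
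\end{proof}

\section{Optimality of the assumptions}\label{s:ex}

\begin{proof}[Proof of Theorem~\ref{t:sharp}]
We work in $\R^2$ and extend everything constantly in the remaining variables. We replace $\varpi(t)$ by $\varpi(\min\{t,1\})$, and we let $\eps>0$ be small, depending on $\varpi$.

\emph{Step 1: the curve.} Put $b_j=\varpi(2^{-j})$ and $a_j=b_j-b_{j-1}/2$. By concavity, $0\le a_j\le b_j$. Moreover
\begin{equation}\label{e:tel}
\sum_{i=1}^j2^ia_i=2^jb_j-b_0 .
\end{equation}
By Young's inequality for convolutions, $(a_j)\in\ell^m$ if and only if $(b_j)\in\ell^m$, for $m=1,2$. Let $G$ be the graph of
\[
\phi(t):=\eps\sum_{j\ge1}a_j2^{-j}\sin(2^jt),
\]
and let $\phi_j$ denote the partial sums. Then $|\phi-\phi_j|\le\eps b_j2^{-j}$, and $|\phi_j''|\le\eps b_j2^j$ by \eqref{e:tel}.

Let $x=(t,\phi(t))$ and $2^{-j-1}<r\le2^{-j}$, taking $j=0$ if $r>1$. Let $L(x,r)$ be the tangent line to the graph of $\phi_j$ at $t$. Over $[t-10r,t+10r]$, the vertical distance between $G$ and $L(x,r)$ is at most $C\eps\varpi(r)r$. So in $B_{10r}(x)$ each of the two sets lies within that distance of the other.

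\emph{Step 2: the solutions.} Let $d=\dist(\cdot,G)$. Take a Whitney partition of unity $\{\chi_i\}$ of $\R^2\setminus G$. It has bounded overlap, $\chi_i$ is supported in $B_{d_i/2}(z_i)$ with $d_i=d(z_i)$, and $|D^l\chi_i|\le Cd_i^{-l}$ for $l\le3$. Let $x_i\in G$ be a point closest to $z_i$, and define
\[
P_i:=\tfrac12\dist\big(\cdot,L(x_i,d_i)\big)^2,\qquad u_2:=\sum_i\chi_iP_i .
\]
Suppose that $z$ lies in the supports of both $\chi_i$ and $\chi_j$. Let $x\in G$ be closest to $z$, and pick $x'\in G$ with $|x'-x|=d(z)$. Both lines pass within $C\eps\varpi(d)d$ of both $x$ and $x'$. Hence, on the support of $\chi_i$,
\[
|D^l(u_2-P_i)|\le C\eps\varpi(d)\,d^{2-l}\quad(l\le3),\qquad |P_i-\tfrac12d^2|\le C\eps\varpi(d)\,d^2 .
\]
So $u_2$, extended by zero on $G$, is $C^{1,1}$ and vanishes exactly on $G$.

Put $f=\Delta u_2$ off $G$ and $f=1$ on $G$. Then $|f-1|\le C\eps\varpi(d)$ and $|\nabla f|\le C\eps\varpi(d)/d$. Use the first bound if $|z-z'|\ge d(z)/2$. Otherwise use the second bound and concavity. In both cases $|f(z)-f(z')|\le C\eps\varpi(|z-z'|)$. So $f$ is as required when $\eps$ is small.

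Let $u_1=u_2$ above $G$, and $u_1=0$ elsewhere. Both functions are nonnegative, are $C^{1,1}$, and satisfy $\Delta u_i=f\chi_{\{u_i>0\}}$ a.e. They are therefore solutions with free boundary $G$. The blow-ups of $u_2$ at $x$ are the functions $\frac12\dist(\cdot,L)^2$, where $L$ is a limit of $(L(x,r)-x)/r$. Those of $u_1$ are the same functions, set equal to zero on one side of $L$. Thus $G=\Reg(u_1)=\Sing(u_2)$.

\emph{Step 3: irregularity.} For (i), suppose that an arc of $G$ has finite length. The function $\phi-\phi_j$ has period $2^{-j}\pi$ for every $j$, so $\phi$ has locally bounded variation on $\R$. The Fej\'er means of $\phi'$ are then bounded in $L^1(0,2\pi)$. For lacunary trigonometric polynomials the $L^1$ and $L^2$ norms are comparable \cite[Chapter V]{Zy}. Hence $\sum a_j^2<\infty$, contrary to the assumption.

For (ii) we have $\sum a_j=\infty$. The slope of $L(x,2^{-j})$ is $\eps\sum_{i\le j}a_i\cos(2^it)$. It tends to $+\infty$ if $2^it\in2\pi\mathbb Z$ for large $i$. It tends to $-\infty$ if $2^it\in\pm\frac{2\pi}3+2\pi\mathbb Z$ for large $i$. Both sets of $t$ are dense. By Baire's theorem, the slopes are unbounded above and below for a dense set of $t$. Since $a_j\to0$, every real number is then a limiting slope. At these points the blow-ups are not unique, and $\Gamma$ has no tangent hyperplane. If countably many $C^1$ hypersurfaces covered $\Gamma\cap U$, Baire's theorem would place a nonempty relatively open part of $\Gamma$ in one of them. This is impossible.

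For (iii) we have $a_j=(1-2^{\alpha-1})2^{-j\alpha}$ and $\phi\in C^1$. If $\Gamma\cap U$ lay in a $C^{1,\beta}$ hypersurface, then $\phi$ would be $C^{1,\beta}$ on an interval. By the periodicity used in (i), it would be $C^{1,\beta}$ on $\R$. This forces $a_j=O(2^{-j\beta})$, and so $\beta\le\alpha$.
\end{proof}

\end{document}
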